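\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\df}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tf}{\operatorname{tf}}

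\begin{document}

\title{Finiteness of maximal real locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an irreducible arithmetic quotient of a bounded symmetric domain. A real variety is called maximal if its real and complex loci have the same total Betti number modulo two. We prove that, in each dimension, only finitely many congruence quotients $X$ have a compactification, or a resolution of one, that carries a maximal real structure. When the domain has no ball factor, the same holds for all irreducible lattices. The real structure need not come from an isometry of the domain. More precisely, the Smith--Thom deficiency is asymptotically at least the absolute value of the orbifold Euler characteristic. It follows that only finitely many Hilbert modular surfaces are birational to a smooth projective maximal surface. The proof combines Benjamini--Schramm convergence with a local lower bound for the deficiency that requires no information about cusps or singularities.
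\end{abstract}

\maketitle

\section{Introduction}
Let $\D$ be a bounded symmetric domain of complex dimension $n$ with Bergman metric $\omega$, and let $G$ be the identity component of its group $\Aut(\D)$ of biholomorphisms. Let $\Gamma\subset\Aut(\D)$ be an arithmetic lattice, which may have torsion and need not be cocompact. We call $\Gamma$ \emph{irreducible} if $\Gamma\cap G$ is irreducible in $G$. We call it a \emph{congruence lattice} if, in addition, it contains the image of a congruence subgroup of the simply connected algebraic group that defines it.

The quotient $X=\Gamma\backslash\D$ is a normal quasi-projective variety \cite{BB66}. The Euler form of $\omega$ is a nonzero constant $e_\D$ times the volume form, and
\[
 \chi(\Gamma)=e_\D\vol(X)
\]
is the orbifold Euler characteristic. The free orbits form a Zariski open subset $X^\circ\subset X$. A \emph{model} of $X$ is an irreducible quasi-projective variety $Y$ together with a proper birational morphism from a Zariski open subset of $Y$ onto $X^\circ$. Thus $X$ itself, its Baily--Borel and toroidal compactifications, and all their blow-ups and resolutions are models.

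A \emph{real structure} on $Y$ is the complex conjugation $c:Y\to Y$ attached to a real form of $Y$. Its fixed locus is denoted by $Y(\R)$. Cohomology is taken with coefficients in $\F_2$, and $\beta(T)=\dim H^*(T)$ is the total Betti number of a space $T$. By the Smith--Thom inequality \cite[Theorem 3.3.6]{Man20}, the \emph{deficiency}
\[
 \df(Y,c)=\beta(Y)-\beta(Y(\R))
\]
is nonnegative. The real variety $(Y,c)$ is \emph{maximal} if its deficiency is zero. For a smooth projective curve of genus $g$, this means that the real locus attains Harnack's bound of $g+1$ components.

The construction of maximal varieties is a basic problem of real algebraic geometry, and few methods are available in higher dimension. Moduli spaces have recently become one of them. Brugall\'e--Schaffhauser \cite{BS21} and Fu \cite{Fu23} obtained infinite families of maximal varieties from moduli of vector bundles, Higgs bundles and sheaves. In the other direction, Kharlamov--R\u{a}sdeaconu \cite{KR23} showed that Hilbert squares often have positive deficiency.

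Much less is known about moduli spaces that are locally symmetric. Their real points have been studied by Shimura \cite{Shi75}, by Ogg \cite{Ogg83} and Snowden \cite{Sno11} for curves, by Goresky--Tai \cite{GT03} for Siegel varieties, and by de Gaay Fortman \cite{dGF22} for ball quotients. The closest result on maximality is due to Kharlamov--Kulikov \cite{KK02}. They constructed a rigid ball quotient surface whose only real structure is not maximal, and so showed that a deformation class of real surfaces need not contain a maximal one. This leaves the following question, which we have not found stated in print in this form.

\begin{problem}\label{problem}
In a given dimension, do infinitely many congruence locally symmetric varieties have a maximal real model?
\end{problem}

Since $\PP^1$ is maximal, the case $n=1$ contains Rademacher's problem on congruence groups of genus zero. That case is accessible to Zograf's eigenvalue method \cite{Zog91}, because the quotient of a maximal curve by conjugation is planar. For $n\geq2$ we know of no earlier finiteness result, and there are two obstacles. The cusps and singularities contribute to both $\beta(Y)$ and $\beta(Y(\R))$, by amounts that depend on the model and can be arbitrarily large. Moreover, a real structure on $Y$ need not preserve $X^\circ$, and so need not lift to $\D$.

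Our main result answers Problem~\ref{problem} in every dimension.

\begin{theorem}\label{thm:main}
Fix $n\geq1$ and $0<\eps<1$. Consider the pairs $(\D,\Gamma)$ with $\dim\D=n$ such that
\begin{enumerate}
\item[(a)] $\Gamma$ is a congruence lattice, or
\item[(b)] no irreducible factor of $\D$ is a ball, and $\Gamma$ is any irreducible lattice.
\end{enumerate}
Outside finitely many isomorphism classes of such pairs, every real structure $c$ on every model $Y$ of $\Gamma\backslash\D$ satisfies
\[
 \df(Y,c)\geq(1-\eps)\,|\chi(\Gamma)|.
\]
In particular, only finitely many of these varieties have a maximal real model.
\end{theorem}

In case (b), the lattice is arithmetic by the theorem of Margulis. The constant is optimal for $n=1$, since a smooth projective model of genus $g$ has $\df\leq2g+2\leq|\chi(\Gamma)|+4$. The congruence hypothesis cannot be dropped for $n=1$: by Belyi's theorem, every maximal curve defined over $\overline\Q$ is a model for a finite-index subgroup of $\mathrm{PSL}_2(\Z)$. We do not treat non-congruence ball quotients of higher dimension.

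\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Only finitely many real quadratic fields have a Hilbert modular surface that is birational to a smooth projective surface with a maximal real structure.
\item For all large $d$, no model of the moduli space of quasi-polarized K3 surfaces of degree $2d$ has a maximal real structure.
\item If $\D$ is irreducible of rank at least two, only finitely many compact complex manifolds covered by $\D$ are homotopy equivalent to a smooth projective maximal variety.
\end{enumerate}
\end{corollary}

Part (3) shows that the behavior found by Kharlamov and Kulikov is the rule in higher rank.

The proof has three steps. Write $X_{\geq R}$ for the set of points of injectivity radius at least $R$. A sequence $X_i=\Gamma_i\backslash\D$ \emph{converges to $\D$}, in the sense of Benjamini and Schramm, if
\[
 \vol\bigl((X_i)_{\geq R}\bigr)/\vol(X_i)\longrightarrow1\qquad\text{for every }R>0.
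\]
Let $b_X$ be the Bergman density of square-integrable holomorphic $n$-forms on $X$, and let $b_\D$ be the corresponding constant for $\D$. The first step is the estimate (Proposition~\ref{prop:bergman})
\begin{equation}\label{eq:step1}
 \int_{X_{\geq R}}(b_\D-b_X)_+\leq\frac{C\vol(X)}{\log R}\qquad(R\geq2).
\end{equation}
It belongs to the circle of Kazhdan's theorem on Bergman kernels in towers of coverings \cite{Kaz83,Rho93,CF16}, and its proof uses L\"uck's bound on the small eigenvalues of an integer matrix \cite{Luc94}.

Holomorphic $n$-forms are birational invariants. Along a convergent sequence, \eqref{eq:step1} therefore shows that a real structure on any model induces an involution $\tau_i$ that is almost an isometry near most points of $X_i$. A comparison of volume growth then gives (Proposition~\ref{prop:fixed})
\begin{equation}\label{eq:step2}
 \vol\{x\in X_i:\ \tau_i\text{ moves $x$ by at most $r$}\}=o(\vol(X_i))\qquad\text{for every }r>0.
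\end{equation}

In the third step, we express the deficiency as twice the rank of a transfer map. This rank can be estimated on an invariant open set $O$ on which the involution acts freely. If $O'\subset O$ has compact complement, then (Lemma~\ref{lem:transfer})
\begin{equation}\label{eq:step3}
 \df(Y,c)\geq\beta(O)-2\beta(O'),
\end{equation}
whatever the topology of the rest of $Y$. By \eqref{eq:step2} and the Gauss--Bonnet formula, we can arrange that $\beta(O)\geq(1-o(1))|\chi(\Gamma_i)|$ and $\beta(O')=o(\vol(X_i))$.

Finiteness follows because every sequence of pairwise non-conjugate lattices of type (a) or (b) converges to $\D$. This rests on theorems of Ab\'ert et al.\ \cite{ABB17}, Levit \cite{Lev20} and Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR26}. Li and Wang \cite{LW26} have used the theorem of Ab\'ert et al.\ to show that the mirrors of reflections in $\mathrm O(n,2)$ are negligible, and to deduce a finiteness theorem for modular forms.

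\section{Effective bounds for Bergman kernels}\label{sec:bergman}
This section proves \eqref{eq:step1} and derives the convergence of the canonical metrics. Throughout the paper, $C$ denotes a positive constant that depends only on $\D$ and may change from line to line.

For $x\in X$ with lift $z\in\D$, put
\[
 \inj(x)=\tfrac12\min_{\gamma\in\Gamma\setminus\{1\}}d(z,\gamma z).
\]
This function is $1$-Lipschitz. For $r\leq\inj(x)$, the ball $B(x,r)$ is an embedded copy of a ball in $\D$. Since $X$ has finite volume, $X_{\geq R}$ is compact for $R>0$.

Let $V$ be the space of square-integrable holomorphic $n$-forms on $X^\circ$. The $L^2$-norm of such a form does not depend on the metric, and such forms extend across analytic subsets. Hence $V$ is the space of canonical forms on any smooth projective variety birational to $X$. For an orthonormal basis $s_1,\ldots,s_p$ of $V$, set
\[
 b_X=\sum_j|s_j|^2,\qquad \Phi=[s_1:\cdots:s_p]:X^\circ\dashrightarrow\PP(V^*).
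\]
Let $X^\can\subset X^\circ$ be the Zariski open set where $b_X>0$ and $\Phi$ is an immersion. It carries the pull-back $\omega_X$ of the Fubini--Study metric. We normalize so that the same construction on $\D$ gives $b_\D$ and $\omega$.

By a form on $X$ we mean a $\Gamma$-invariant form on $\D$. Equivalently, it is an invariant form on a finite regular manifold cover of $X$. That cover is a complete K\"ahler manifold, so the Hodge Laplacian $\Delta$ is essentially self-adjoint and preserves types. Moreover,
\begin{equation}\label{eq:hodge}
 L^2\Omega^n=\ker\Delta\oplus\overline{\operatorname{im}d}\oplus\overline{\operatorname{im}d^*},
\end{equation}
and $V$ is the $(n,0)$-part of $\ker\Delta$.

Choose a maximal $1$-separated set $S\subset X_{\geq10}$, and put $B_s=B(s,2)$ for $s\in S$. Then $|S|\leq C\vol(X)$, and each $B(s,3)$ meets at most $C$ others. For a tuple $J=(s_0,\ldots,s_p)$, the intersection $B_J=B_{s_0}\cap\cdots\cap B_{s_p}$ is empty or isometric to a convex subset of $\D$. For a \v{C}ech cochain $\alpha=(\alpha_J)$ of forms, put
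\[
 \|\alpha\|_*^2=\sum_J\sup_{B_J}|\alpha_J|^2.
\]
We regard a global form as a $0$-cochain. Local elliptic regularity gives an integer $m=m(n)$ with
\begin{equation}\label{eq:elliptic}
 \|\alpha\|_*\leq C\|(1+\Delta)^m\alpha\|_{L^2}
\end{equation}
for every form $\alpha$ in the domain of $\Delta^m$.

The next lemma says that an almost closed form on the thick part is near a closed form, up to an error lying in a space of small dimension. Put $R_0=4n+22$.

\begin{lemma}\label{lem:cech}
There is a linear map $I$ from smooth $n$-forms on $X$ to a finite-dimensional Hermitian space $E$, with $\|I\alpha\|\leq C\|\alpha\|_*$, that has the following property. For $0<\lambda<1$ there is an orthogonal projection $P_\lambda$ of $E$ with
\[
 \rk P_\lambda\leq C\vol(X)/\log(1/\lambda),
\]
such that every smooth $n$-form $\alpha$ supported in $X_{\geq R_0}$ admits a compactly supported form $\eta$ with
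\[
 d\eta=d\alpha,\qquad
 \|\eta\|_{L^2}\leq C\bigl(\lambda^{-1}\|d\alpha\|_*+\|P_\lambda I\alpha\|\bigr).
\]
\end{lemma}

\begin{proof}
We follow the \v{C}ech--de Rham argument \cite[Sections 8--9]{BT82} and keep track of norms. Let $\delta$ be the \v{C}ech differential, with signs chosen so that it commutes with $d$. Choose a base point in each nonempty $B_J$, and let $\kappa$ be the Poincar\'e operator of the geodesic contraction to that point. Then $d\kappa+\kappa d$ is the identity on forms of positive degree. On functions, $\kappa d$ subtracts the value at the base point. Both $\delta$ and $\kappa$ have norm at most $C$ for $\|\cdot\|_*$.

Choose a partition of unity $(\rho_s)$ on $\{\inj>10\}$ with $\rho_s$ supported in $B(s,3/2)$ and $|d\rho_s|\leq C$. Say that a cochain has \emph{depth} $t$ if it vanishes on every tuple containing a vertex $s$ with $\inj(s)<t$. For a cochain $\gamma$ of depth $20$, put $(h\gamma)_J=\sum_s\rho_s\gamma_{sJ}$. Then
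\[
 \|dh\gamma\|_*\leq C(\|\gamma\|_*+\|d\gamma\|_*),\qquad\text{and}\qquad
 \delta h\gamma=\gamma\quad\text{if }\delta\gamma=0.
\]
The operators $d$, $\kappa$ and $h$ preserve depth, and $\delta$ lowers it by at most $4$.

Given $\alpha$, set $\alpha_0=(\alpha|_{B_s})_s$ and $\alpha_{p+1}=\delta\kappa\alpha_p$ for $0\leq p<n$. Then
\begin{equation}\label{eq:zigzag}
 \delta\alpha_p=0,\qquad d\alpha_{p+1}=-\delta\kappa\,d\alpha_p,
\end{equation}
and so $\|d\alpha_p\|_*\leq C\|d\alpha\|_*$ for all $p\leq n$. Let $E$ be the space of constant $n$-cochains of depth $20$. The components of $\alpha_n$ are functions. Define $I\alpha\in E$ by evaluating them at the base points, on the tuples allowed in $E$. Clearly $\|I\alpha\|\leq C\|\alpha\|_*$.

The restriction of $\delta$ to $E$ is given by an integer matrix of norm at most $C$, and $\dim E\leq C\vol(X)$. Let $P_\lambda$ be the spectral projection for its singular values in $(0,\lambda)$. The product of the squares of the nonzero singular values is a positive integer. Hence $\lambda^{\rk P_\lambda}C^{\dim E}\geq1$, which is the required bound on the rank. This is L\"uck's argument \cite{Luc94}.

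Now suppose that $\alpha$ is supported in $X_{\geq R_0}$. Then every $\alpha_p$ has depth $20$, and $\xi=I\alpha$ satisfies $\alpha_n-\xi=\kappa\,d\alpha_n$. In particular, $\|\delta\xi\|\leq C\|d\alpha\|_*$. The orthogonal projection $\xi'$ of $\xi$ to $E\cap\ker\delta$ therefore satisfies
\[
 \|\xi-\xi'\|\leq\|P_\lambda\xi\|+C\lambda^{-1}\|d\alpha\|_*.
\]
Define
\[
 \eta_n=\alpha_n-\xi',\qquad \eta_p=\kappa\,d\alpha_p+dh\eta_{p+1}\quad(p=n-1,\ldots,0).
\]
By descending induction, $\eta_p$ has depth $20$, $d\eta_p=d\alpha_p$ and $\delta\eta_p=0$. For the last identity, \eqref{eq:zigzag} gives $\delta\eta_p=-d\alpha_{p+1}+d\eta_{p+1}=0$. The same induction gives
\[
 \|\eta_p\|_*\leq C(\|d\alpha\|_*+\|\xi-\xi'\|).
\]
The components of $\eta_0$ glue to a form on $\bigcup_sB_s$ that vanishes outside $X_{\geq18}$. Its extension by zero is the required $\eta$.
\end{proof}

\begin{proposition}\label{prop:bergman}
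The estimate \eqref{eq:step1} holds for every $\Gamma$ and every $R\geq2$.
\end{proposition}

\begin{proof}
The integrand is at most $b_\D$, so we may assume $R\geq2R_0$. Put $T=R-R_0$. Fix a real even Schwartz function $\phi$ with $\phi(0)=1$ whose Fourier transform is supported in $[-1,1]$, and let $A=\phi(T\sqrt\Delta)$.

For $x\in X_{\geq R}$, choose a unit $(n,0)$-covector $e_x$ at $x$. Define the smooth $(n,0)$-form $k_x$ by $\langle f,k_x\rangle=\langle(Af)(x),e_x\rangle$. By finite propagation speed \cite{CGT82}, $k_x$ is supported in the closed ball of radius $T$ about $x$, and it is a copy of the corresponding form on $\D$. Let $H$ be the harmonic projection. Since $HA=H$, we have $\|Hk_x\|^2=b_X(x)$. The same identity on $\D$ gives $\|k_x\|^2\geq b_\D$.

The Hodge star multiplies $k_x$ by a scalar of absolute value one, and it exchanges the last two summands of \eqref{eq:hodge}. The exact and coexact components of $k_x$ thus have the same norm. If $\eta$ has compact support and $d\eta=dk_x$, then $k_x$ and $\eta$ have the same coexact component. Therefore
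\begin{equation}\label{eq:coexact}
 b_\D-b_X(x)\leq\|k_x\|^2-\|Hk_x\|^2\leq2\|\eta\|^2.
\end{equation}

By \eqref{eq:elliptic}, the functional $f\mapsto\langle((1+\Delta)^{-m}f)(x),e_x\rangle$ is represented by a form $v_x$ with $\|v_x\|\leq C$, and $k_x=(1+\Delta)^mAv_x$. A second application of \eqref{eq:elliptic} gives
\[
 \|dk_x\|_*\leq C\sup_{u\geq0}\,u(1+u^2)^{2m}|\phi(Tu)|\leq C/T.
\]
Apply Lemma~\ref{lem:cech} to $k_x$ with $\lambda=T^{-1/2}$. Together with \eqref{eq:coexact}, it yields
\[
 (b_\D-b_X(x))_+\leq C\bigl(T^{-1}+\|P_\lambda Ik_x\|^2\bigr).
\]

It remains to integrate the last term. By \eqref{eq:elliptic}, the operator $IA:L^2\Omega^n\to E$ has norm at most $C$. For an $(n,0)$-form $f$ supported in $X_{\geq R}$, we have $IAf=\int\langle f(x),e_x\rangle\,Ik_x\,dx$. Hence every unit vector $u\in E$ satisfies
\[
 \int_{X_{\geq R}}|\langle Ik_x,u\rangle|^2\,dx\leq C.
\]
Summing over an orthonormal basis of the range of $P_\lambda$, we find that the integral of $\|P_\lambda Ik_x\|^2$ is at most $C\rk P_\lambda\leq C\vol(X)/\log T$.
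\end{proof}

Fix $o\in\D$. A \emph{chart at $x\in X$} is a map $u:\D\to X$ with $u(o)=x$ obtained by composing an element of $G$ with the quotient map.

\begin{corollary}\label{cor:good}
If $X_i$ converges to $\D$, there are measurable sets $\Omega_i\subset X_i$ with $\vol(X_i\setminus\Omega_i)=o(\vol(X_i))$ and the following property. Let $x_i\in\Omega_i$ be arbitrary, with charts $u_i$ at $x_i$. Then $\inj(x_i)\to\infty$, each compact subset of $\D$ is embedded in $X_i^\can$ by $u_i$ for large $i$, and $u_i^*\omega_{X_i}\to\omega$ smoothly on compact sets.
\end{corollary}

\begin{proof}
Put $F_i(x)=\int_{B(x,1)}(b_\D-b_{X_i})_+$. By Proposition~\ref{prop:bergman} and Fubini's theorem, $\int_{X_i}F_i=o(\vol(X_i))$. If $R_i\to\infty$ slowly enough, then
\[
 \Omega_i=\{x:\ \inj(x)>R_i,\ F_i(x)<1/R_i\}
\]
has the stated volume.

Pull back an orthonormal basis of canonical forms by $u_i$, write the results as $f_j\,dz_1\cdots dz_n$, and put $K_i(z,w)=\sum_jf_j(z)\overline{f_j(w)}$. The map $u_i$ is injective on $B(o,R_i)$, so $K_i(z,z)$ is at most the Bergman kernel of that ball. These kernels converge to the Bergman kernel $K_\D$ of $\D$. Thus the $K_i$ form a normal family, and every limit $K$ satisfies $K(z,z)\leq K_\D(z,z)$. Equality holds on $B(o,1)$, because $F_i(x_i)\to0$. By analyticity, $K=K_\D$.

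Hence $K_i\to K_\D$ with all derivatives on compact sets. In particular, $K_i(z,z)$ is eventually positive there, and the complex Hessian of $\log K_i(z,z)$ converges to that of $\log K_\D(z,z)$. This gives both assertions.
\end{proof}

\section{Real structures and fixed loci}\label{sec:fixed}
The aim of this section is \eqref{eq:step2}. Write $v(R)$ for the volume of a ball of radius $R$ in $\D$, and $N_r(P)$ for the closed $r$-neighborhood of a set $P$. By a \emph{proper subspace} we mean a connected complete totally geodesic submanifold $P\neq\D$.

\begin{lemma}\label{lem:entropy}
There is $a>0$ with the following property. For each $r>0$ there is $C_r$ such that
\[
 \vol\bigl(N_r(P)\cap B(z,R)\bigr)\leq C_r\,e^{-aR}\,v(R)
\]
for all proper subspaces $P$, all $z\in\D$ and all $R\geq1$.
\end{lemma}

\begin{proof}
We may assume that $o$ is the point of $P$ nearest to $z$. Identify $T_o\D$ with the summand $\mathfrak p$ of a Cartan decomposition. Then $\mathfrak q=T_oP$ is a Lie triple system. For a unit vector $w\in\mathfrak p$, let $J_w$ be the nonnegative square root of $(\operatorname{ad}w)^2|_{\mathfrak p}$. Put
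\[
 h_\D=\max_{w\in\mathfrak p}\tr J_w,\qquad h_P=\max_{w\in\mathfrak q}\tr(J_w|_{\mathfrak q}),
\]
with $h_P=0$ if $P$ is a point. The Jacobian of the exponential map at $tw$ is $\det(\sinh(tJ_w)/tJ_w)$. Hence $v(R)=e^{(h_\D+o(1))R}$, while a ball of radius $R\geq1$ in $P$ has volume at most $CR^{2n}e^{h_PR}$.

Suppose that $h_P=h_\D$, and let $w\in\mathfrak q$ attain the maximum. Choose a maximal abelian subspace $\mathfrak a\ni w$ and a system of positive roots that are nonnegative on $w$. On the closed positive chamber, the trace is the linear form $\sum_{\alpha>0}m_\alpha\alpha$. So $w$ is proportional to the dual vector $\sum m_\alpha H_\alpha$, which is regular. It follows that $\ker J_w=\mathfrak a$. As $J_w$ has trace zero on $\mathfrak q^\perp$, we get $\mathfrak q\supset\mathfrak a^\perp$. For a nonzero vector $y$ in a root space $\mathfrak p_\alpha\subset\mathfrak a^\perp$, the element $[[w,y],y]\in\mathfrak q$ is a nonzero multiple of $H_\alpha$. These vectors span $\mathfrak a$, so $\mathfrak q=\mathfrak p$, a contradiction.

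The proper Lie triple systems form a compact set, so $h_P\leq h_\D-2a$ for some $a>0$ independent of $P$. The nearest point projection to $P$ is $1$-Lipschitz. Hence $N_r(P)\cap B(z,R)$ lies within distance $r$ of $P\cap B(o,R)$. By a packing argument, its volume is at most a constant depending on $r$ times the volume in $P$ of $P\cap B(o,R+1)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:count}
Let $R\geq1$, and let $\Sigma\subset X_{\geq3R}$ be measurable. Suppose that for each $x\in\Sigma$ there are a chart $u$ at $x$ and a proper subspace $P$ with $u^{-1}(\Sigma)\cap B(o,2R)\subset N_r(P)$. Then
\[
 \vol(\Sigma)\leq C_r\,e^{-aR}\vol(X).
\]
\end{lemma}

\begin{proof}
Fubini's theorem gives
\[
 v(R)\vol(\Sigma)=\int_X\vol\bigl(\Sigma\cap B(y,R)\bigr)\,dy.
\]
If $x\in\Sigma\cap B(y,R)$, then $B(y,R)$ is the image, under the chart at $x$, of a ball of radius $R$ contained in $B(o,2R)$. By Lemma~\ref{lem:entropy}, the integrand is at most $C_re^{-aR}v(R)$.
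\end{proof}

As a first consequence, convergence passes to extensions of bounded degree. This will let us move from $G$ to $\Aut(\D)$. For subgroups of a fixed arithmetic lattice in $\mathrm{PO}^+(n,2)$, that passage is carried out in \cite[Proposition 2.4]{LW26} by a different argument.

\begin{corollary}\label{cor:extension}
Let $\Gamma_i'\triangleleft\Gamma_i$ have index at most $m$. If $X_i'=\Gamma_i'\backslash\D$ converges to $\D$, then so does $\Gamma_i\backslash\D$.
\end{corollary}

\begin{proof}
Fix $r>0$ and $R\geq1$. For a nontrivial coset $\theta\in\Gamma_i/\Gamma_i'$, put
\[
 \Sigma=\{x\in X_i':\ \inj(x)\geq3R+mr,\ d(x,\theta x)\leq r\}.
\]
Let $z$ lift a point of $\Sigma$, and choose $\gamma\in\theta$ with $d(z,\gamma z)\leq r$. If $l\leq m$ is the order of $\theta$, then $\gamma^l\in\Gamma_i'$ moves $z$ by at most $mr$. Hence $\gamma^l=1$.

Let $w\in B(z,2R)$ lift another point of $\Sigma$, with corresponding element $\gamma'\in\theta$. Then $\gamma^{-1}\gamma'\in\Gamma_i'$ moves $z$ by at most $4R+2r$, so $\gamma'=\gamma$. The circumcenter of the $\langle\gamma\rangle$-orbit of $w$ is fixed by $\gamma$ and lies within $mr$ of $w$. The fixed set of $\gamma$ is a proper subspace, so Lemma~\ref{lem:count} gives $\vol(\Sigma)\leq C_{mr}e^{-aR}\vol(X_i')$.

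A point of $X_i'$ whose image in $\Gamma_i\backslash\D$ has injectivity radius less than $r/2$ either lies in one of these sets or has $\inj<3R+mr$. Let $i\to\infty$ and then $R\to\infty$.
\end{proof}

We turn to real structures. Assume that $X^\can\neq\emptyset$. A \emph{weak model} of $X$ is an irreducible quasi-projective variety $Y$ with a proper birational morphism $\pi:Y^1\to X^\can$, where $Y^1\subset Y$ is Zariski open. Every model is a weak model.

\begin{lemma}\label{lem:descent}
Let $c$ be a real structure on a weak model $Y$. There is a smooth variety $M$ that contains $X^\can$ as an open subset and has the following properties.
\begin{enumerate}
\item The metric $\omega_X$ extends to $M$, and $M$ has an isometric antiholomorphic involution $\tau$.
\item The map $\pi$ extends to a proper birational morphism $\pi:Y^1\cup cY^1\to M$ with $\pi c=\tau\pi$.
\end{enumerate}
\end{lemma}

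\begin{proof}
Let $Z$ be the normalization of the closure of $\Phi(X^\can)$ in the field $\C(X)$. The induced morphism $X^\can\to Z$ is birational and quasi-finite. By Zariski's main theorem, it is an open immersion.

The involution $c$ acts on $\C(X)=\C(Y)$. It also acts on $V$, by the anti-unitary map $s\mapsto\overline{c^*s}$. It therefore induces an antiholomorphic isometry of $\PP(V^*)$ and a compatible real structure $\tau$ on $Z$. Put $M=X^\can\cup\tau X^\can$. This variety is smooth and is immersed in $\PP(V^*)$. The pull-back of the Fubini--Study metric gives (1).

The morphisms $\pi:Y^1\to X^\can$ and $\tau\pi c:cY^1\to\tau X^\can$ agree as rational maps, so they glue. For the glued map, $Y^1$ is open in $\pi^{-1}(X^\can)$. It is also closed there, since it is proper over $X^\can$. As $Y$ is irreducible, $\pi^{-1}(X^\can)=Y^1$. Likewise $\pi^{-1}(\tau X^\can)=cY^1$. Hence $\pi$ is proper.
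\end{proof}

Suppose now that $X_i$ converges to $\D$ and that $c_i$ is a real structure on a weak model $Y_i$. Let $\Omega_i$ be as in Corollary~\ref{cor:good} and $(M_i,\tau_i)$ as in Lemma~\ref{lem:descent}. Write $d_i$ for the Riemannian distance of $M_i$. Volumes of subsets of $X_i$ are still measured with $\omega$. The precise form of \eqref{eq:step2} is the following.

\begin{proposition}\label{prop:fixed}
For each $r>0$, the set $\Sigma_i=\{x\in\Omega_i:\ d_i(x,\tau_ix)\leq r\}$ has volume $o(\vol(X_i))$.
\end{proposition}

\begin{proof}
Fix $R\geq1$. We claim that for large $i$ the set $\Sigma_i$ satisfies the hypothesis of Lemma~\ref{lem:count}, with $r+1$ in place of $r$. Otherwise, after passing to a subsequence, the hypothesis fails at points $x_i\in\Sigma_i$. Choose charts $u_i$ at these points.

By Corollary~\ref{cor:good}, for each $L$ and large $i$, the $d_i$-ball of radius $L$ about $x_i$ lies in $u_i(B(o,2L))$. Moreover, the pulled-back distances converge to $d$ uniformly on compact sets. The maps $u_i^{-1}\tau_iu_i$ are thus defined on balls that exhaust $\D$. They preserve the pulled-back distances and move $o$ by at most $r+o(1)$. By the Arzel\`a--Ascoli theorem, a subsequence converges on compact sets to an isometric involution $\sigma$ of $\D$.

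The limit $\sigma$ is antiholomorphic, so its fixed set $P$ is a proper subspace. For large $i$, every $z\in u_i^{-1}(\Sigma_i)\cap B(o,2R)$ satisfies $d(z,\sigma z)\leq r+1$. The midpoint of $z$ and $\sigma z$ lies in $P$, so $z\in N_{r+1}(P)$. This contradicts the choice of $x_i$ and proves the claim.

Lemma~\ref{lem:count} now gives $\limsup_i\vol(\Sigma_i)/\vol(X_i)\leq C_{r+1}e^{-aR}$ for every $R$.
\end{proof}

\section{Transfer and Smith--Thom deficiency}\label{sec:deficiency}
We now establish \eqref{eq:step3} and apply it along a convergent sequence.

For a space $T$ with an involution, let $H^*_{\Z/2}(T)$ be its Borel equivariant cohomology. It is a graded module over $\F_2[t]$, and it fits into the Gysin sequence
\[
 \cdots\longrightarrow H^{k-1}_{\Z/2}(T)\xrightarrow{\ t\ }H^k_{\Z/2}(T)\longrightarrow H^k(T)\xrightarrow{\ \tf_T\ }H^k_{\Z/2}(T)\xrightarrow{\ t\ }\cdots.
\]
The transfer $\tf_T$ commutes with pull-back by equivariant maps.

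For a real variety $Y$, the module $H^*_{\Z/2}(Y)$ is finitely generated, and its rank is $\beta(Y(\R))$ by the localization theorem \cite[Chapter 1]{AP93}. If it has $s$ cyclic torsion summands, then $t$ has kernel of dimension $s$ and cokernel of dimension $\beta(Y(\R))+s$. Exactness gives
\begin{equation}\label{eq:transfer}
 \df(Y,c)=2\rk(\tf_Y).
\end{equation}
For a manifold $O$ with a free involution and $\beta(O)<\infty$, the equivariant cohomology is the cohomology of the quotient. It is finite-dimensional, and the same argument gives $\beta(O)=2\rk(\tf_O)$.

\begin{lemma}\label{lem:transfer}
Let $(Y,c)$ and $(M,\tau)$ be as in Lemma~\ref{lem:descent}. Let $O\subset M$ be an invariant open set on which $\tau$ acts freely, with $\beta(O)<\infty$. Let $O'\subset O$ be an open subset such that $K=O\setminus O'$ is compact. Then
\[
 \df(Y,c)\geq\beta(O)-2\beta(O').
\]
\end{lemma}

\begin{proof}
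Put $\widetilde O=\pi^{-1}(O)$ and $\widetilde K=\pi^{-1}(K)$. The first set is open in $Y$, and the second is compact. Let $N$ be the kernel of $H^*(O)\to H^*(O')$. A class $\xi\in N$ lifts to $H^*(O,O\setminus K)$. By excision,
\[
 H^*(\widetilde O,\widetilde O\setminus\widetilde K)\simeq H^*(Y,Y\setminus\widetilde K).
\]
So $\pi^*\xi$ is the restriction of a class $\widetilde\xi\in H^*(Y)$. Let $\bar\pi:\widetilde O/c\to O/\tau$ be the induced map. By naturality,
\[
 \tf_Y(\widetilde\xi)\big|_{\widetilde O/c}=\bar\pi^*\tf_O(\xi).
\]

The map $\bar\pi$ is proper and generically one-to-one. It therefore sends the mod $2$ Borel--Moore fundamental class of $\widetilde O/c$ to that of the manifold $O/\tau$. By the projection formula and Poincar\'e duality, $\bar\pi^*$ is injective. Consequently,
\[
 \rk(\tf_Y)\geq\dim\tf_O(N)\geq\rk(\tf_O)-\beta(O')=\tfrac12\beta(O)-\beta(O').
\]
Now apply \eqref{eq:transfer}.
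\end{proof}

To bound $\beta(O)$ from below, we use the chopping theorem of Cheeger and Gromov \cite[Theorem 0.1]{CG91} in the following form.

\begin{theorem}\label{thm:chopping}
Let $W$ be a subset of a complete Riemannian manifold of bounded sectional curvature. There is a codimension-zero submanifold $U$ with smooth boundary such that
\[
 W\subset U\subset N_1(W),\qquad \vol(\partial U)\leq C_0\vol\bigl(N_1(W)\setminus W\bigr),\qquad \|\mathrm{II}_{\partial U}\|\leq C_0.
\]
Here $C_0$ depends only on the dimension and the curvature bound, and $U$ can be chosen invariant under all isometries that preserve $W$.
\end{theorem}

\begin{lemma}\label{lem:euler}
For a measurable set $W\subset X_{\geq3}$, there is a compact codimension-zero submanifold $U\subset N_1(W)$ with smooth boundary such that
\[
 \rk\bigl(H^*(U,\partial U)\to H^*(U)\bigr)\geq|\chi(\Gamma)|-C\vol(X\setminus W).
\]
\end{lemma}

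\begin{proof}
Apply Theorem~\ref{thm:chopping} to the inverse image of $W$ in a finite regular manifold cover of $X$. The deck group acts freely over $N_1(W)$, so the result descends to a compact manifold $U$ with $W\subset U\subset N_1(W)$ and $\vol(\partial U)\leq C\vol(X\setminus W)$.

The second fundamental form of $\partial U$ is bounded, so the Gauss--Bonnet--Chern formula gives
\[
 |\chi(U)-e_\D\vol(U)|\leq C\vol(\partial U).
\]
For the same reason, and because $\partial U\subset X_{\geq2}$, the closed manifold $\partial U$ has bounded curvature and injectivity radius bounded below. It thus has a good cover by at most $C\vol(\partial U)$ balls whose nerve has bounded degree. Hence $\beta(\partial U)\leq C\vol(\partial U)$. The rank in question is at least $\beta(U)-\beta(\partial U)\geq|\chi(U)|-\beta(\partial U)$.
\end{proof}

\begin{theorem}\label{thm:limit}
Suppose that $X_i=\Gamma_i\backslash\D$ converges to $\D$. Then $X_i^\can\neq\emptyset$ for large $i$, and any real structures $c_i$ on weak models $Y_i$ of $X_i$ satisfy
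\[
 \liminf_{i\to\infty}\frac{\df(Y_i,c_i)}{|\chi(\Gamma_i)|}\geq1.
\]
\end{theorem}

\begin{proof}
The first assertion is part of Corollary~\ref{cor:good}. Take $r=10$ in Proposition~\ref{prop:fixed}, and put
\[
 W_i=\Omega_i\setminus\Sigma_i,\qquad W_i^+=W_i\cup\tau_iW_i\subset M_i,\qquad \nu_i=\vol(X_i\setminus W_i).
\]
Then $\nu_i=o(\vol(X_i))$, and $\tau_i$ moves every point of $W_i^+$ by more than $10$.

In this proof, balls are taken in $(M_i,d_i)$. By Corollary~\ref{cor:good}, and since $\tau_i$ is an isometry, balls of any fixed radius about points of $W_i^+$ converge smoothly to balls in $\D$, uniformly in the center. For large $i$ and every $q\in W_i^+$, the ball $B(q,10)$ is therefore relatively compact and $2$-bilipschitz to a ball in $\D$, and $B(q,3)$ is strongly convex.

Let $Q_i$ be maximal among the $\tau_i$-invariant $1$-separated subsets of $W_i^+$. It is finite, because $X_i$ has finite volume. Every $x\in W_i^+$ has distance less than $1$ from $Q_i$, since otherwise we could adjoin $x$ and $\tau_ix$. Set
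\[
 O_i=\bigcup_{q\in Q_i}B(q,3).
\]
This set is invariant, $\tau_i$ acts freely on it, and it contains all points within distance $2$ of $W_i^+$. It has a finite good cover, so $\beta(O_i)<\infty$.

Call $q\in Q_i$ \emph{peripheral} if the closure of $B(q,3)$ is not contained in $O_i$. Let $O_i'$ be the union of the balls $B(q,3)$ over peripheral $q$. The set $O_i\setminus O_i'$ is closed in $O_i$. It lies in the union of the closures of the remaining balls, which is a compact subset of $O_i$. So $O_i\setminus O_i'$ is compact.

If $q$ is peripheral, the closure of $B(q,3)$ contains a point $z$ at distance at least $2$ from $W_i^+$. When $q\in W_i$, the ball $B(z,1)\subset B(q,4)$ lies in $X_i\setminus W_i$ and has volume at least $1/C$. The balls $B(q,4)$ have bounded overlap, so $W_i$ contains at most $C\nu_i$ peripheral points. By symmetry, so does $\tau_iW_i$. The peripheral balls form a good cover of $O_i'$ whose nerve has bounded degree. Hence
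\[
 \beta(O_i')\leq C\nu_i.
\]

Let $U_i$ be given by Lemma~\ref{lem:euler} for $W_i$. For large $i$, Corollary~\ref{cor:good} shows that $U_i$ lies in $X_i^\can$ and within $d_i$-distance $2$ of $W_i$. Thus $U_i\subset O_i$. By excision, the map $H^*(U_i,\partial U_i)\to H^*(U_i)$ factors through $H^*(O_i)$, so
\[
 \beta(O_i)\geq|\chi(\Gamma_i)|-C\nu_i.
\]
Lemma~\ref{lem:transfer} gives $\df(Y_i,c_i)\geq|\chi(\Gamma_i)|-C\nu_i$. Since $e_\D\neq0$, we have $\nu_i=o(|\chi(\Gamma_i)|)$.
\end{proof}

\section{Finiteness of maximal real models}\label{sec:finiteness}
It remains to check that Theorem~\ref{thm:limit} applies to the lattices of Theorem~\ref{thm:main}. We first collect the known convergence results.

\begin{theorem}\label{thm:known}
Let $\Gamma_i\subset G$ be pairwise non-conjugate irreducible arithmetic lattices. Then $\Gamma_i\backslash\D$ converges to $\D$ in each of the following cases.
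\begin{enumerate}
\item $G$ has real rank at least two and property~\textup{(T)} \cite[Theorem 1.5]{ABB17}.
\item $G$ has real rank at least two and the $\Gamma_i$ are congruence lattices \cite{Lev20}.
\item The degrees of the trace fields of the $\Gamma_i$ tend to infinity \cite{FHR26}.
\end{enumerate}
\end{theorem}

For the ball we need two further facts from \cite{ABB17}. Here $G$ is simple.
\begin{enumerate}
\item[(F1)] If $\Gamma_i\backslash\D$ does not converge to $\D$, then suitable conjugates of a subsequence converge in the Chabauty topology to a Zariski dense subgroup of $G$. This follows from the description of convergence by invariant random subgroups and the Borel density theorem for them \cite[Sections 2--3]{ABB17}.
\item[(F2)] Let $\Lambda\subset G$ be a lattice that is the image of $\widetilde{\mathbf G}(\mathcal O_k)$, where $\widetilde{\mathbf G}$ is simply connected and simple over a number field $k$. If $\Lambda_i\subset\Lambda$ are congruence subgroups whose indices tend to infinity, then the proportion of $\Lambda/\Lambda_i$ fixed by any given $\gamma\in\Lambda\setminus\{1\}$ tends to zero \cite[Theorem 1.11]{ABB17}.
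\end{enumerate}
In (F2), the quotients $\Lambda_i\backslash\D$ converge to $\D$. Indeed, $\Lambda\backslash\D$ has finite volume, and only finitely many elements of $\Lambda$ move some point of a given compact set by at most $2R$.

The case of the disc in the next proposition is due to Fr\k{a}czyk and Raimbault \cite{FR19}. For balls we follow their division according to the degree of the trace field.

\begin{proposition}\label{prop:convergence}
Let $\Gamma_i\subset\Aut(\D)$ be pairwise non-conjugate lattices, all of type \textup{(a)} or all of type \textup{(b)} in Theorem~\ref{thm:main}. Then $\Gamma_i\backslash\D$ converges to $\D$.
\end{proposition}

\begin{proof}
It suffices to find a convergent subsequence of any given subsequence. The normalizer in $\Aut(\D)$ of a lattice of $G$ is a lattice, so a given lattice of $G$ equals $\Gamma\cap G$ for only finitely many $\Gamma$. By Corollary~\ref{cor:extension}, we may thus assume that $\Gamma_i\subset G$.

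In case (b), every simple factor of $G$ has rank at least two, and Theorem~\ref{thm:known}(1) applies. In case (a), parts (2) and (3) reduce us to $G=\mathrm{PU}(n,1)$ and trace fields $k_i\subset\R$ of bounded degree. Suppose that no subsequence converges to $\D$.

Embed $G$ in $\mathcal A=\End(\mathfrak g)$ by the adjoint representation, which is absolutely irreducible. The field $k_i$ is totally real, and $\Gamma_i$ lies in the $k_i$-points of an adjoint group that is compact at the other real places. Hence the trace of an element of $\Gamma_i$ is an integer of $k_i$ whose images under the other embeddings have absolute value at most $\dim G$. Since the degrees are bounded, only finitely many of these traces lie in any bounded interval.

By (F1), we may assume that $\Gamma_i$ converges to a Zariski dense subgroup. In that subgroup, choose $h_1,\ldots,h_l$ that span $\mathcal A$ and generate a Zariski dense group $H$. Choose $\gamma_{i,j}\in\Gamma_i$ with $\gamma_{i,j}\to h_j$. For large $i$, the $\gamma_{i,j}$ span $\mathcal A$, and their products of length two and three have the same traces as the corresponding products of the $h_j$. The trace form is nondegenerate, so $h_j\mapsto\gamma_{i,j}$ extends to an algebra automorphism of $\mathcal A$. By Zariski density, it restricts to an automorphism of $G$. These automorphisms tend to the identity, so they are eventually inner. After conjugating, we have $H\subset\Gamma_i$ for all $i$.

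Let $k\subset k_i$ be the field generated by the traces of $H$. These traces are unbounded, because $H$ is unbounded and spans $\mathcal A$. So the only embedding of $k_i$ that fixes $k$ is the given one, and $k_i=k$.

Put $L=\sum_j\mathcal O_kh_j$. The $\mathcal O_k$-span $\mathcal R_i$ of $\Gamma_i$ is a ring that lies between $L$ and its dual for the trace form. There are finitely many such rings, so we may assume that $\mathcal R_i=\mathcal R$ is constant. Then all $\Gamma_i$ come from the same $k$-group, and they lie in the arithmetic lattice $\Lambda_0=G\cap\mathcal R^\times$. Their indices tend to infinity, since $\Lambda_0$ is finitely generated.

Take $\Lambda$ as in (F2) for this $k$-group, and let $\Lambda'$ be the normal core of $\Lambda\cap\Lambda_0$ in $\Lambda_0$. The groups $\Gamma_i\cap\Lambda'$ are congruence subgroups of $\Lambda$, and they are normal of bounded index in $\Gamma_i$. By (F2) and Corollary~\ref{cor:extension}, $\Gamma_i\backslash\D$ converges to $\D$. This is a contradiction.
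\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many bounded symmetric domains of dimension $n$. If the theorem failed, one of them would carry pairwise non-conjugate lattices $\Gamma_i$ of the same type, with real models satisfying $\df(Y_i,c_i)<(1-\eps)|\chi(\Gamma_i)|$. By Proposition~\ref{prop:convergence}, the quotients converge to $\D$. This contradicts Theorem~\ref{thm:limit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) The groups $\mathrm{PSL}_2(\mathcal O_K)$ are congruence lattices, and distinct fields $K$ give non-conjugate groups. By Proposition~\ref{prop:convergence} and Theorem~\ref{thm:limit}, it suffices to prove the following: if $n=2$ and $X^\can\neq\emptyset$, then every smooth projective surface $Y$ birational to $X$ is a weak model.

Let $\overline X$ be a smooth compactification of $X^\circ$. It has a nonzero canonical form, so it has a unique minimal model $X_{\min}$. The curves contracted by $\overline X\to X_{\min}$ lie in the base locus of the canonical system. Hence $X^\can$ is an open subset of $X_{\min}$. The birational morphism $Y\to X_{\min}$ then makes $Y$ a weak model.

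(2) These moduli spaces are arithmetic quotients of the type IV domain of dimension $19$, and their volumes tend to infinity with $d$ \cite{GHS07}. Apply case (b) of Theorem~\ref{thm:main}.

(3) By Siu's strong rigidity theorem \cite{Siu80,Siu81}, a compact K\"ahler manifold that is homotopy equivalent to such a quotient is biholomorphic or antibiholomorphic to it. In either case, a maximal real structure on the manifold gives one on the quotient. Apply case (b) again.
\end{proof}

\end{document}
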